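\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, mathrsfs}

\newtheorem{introthm}{Theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathscr{C}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[Nonseparable C*-algebras with the Lifting Property]{Nonseparable C*-algebras with the Lifting Property Are All Completely Isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to complete isomorphism, there is exactly one nonseparable $C^*$-algebra with the lifting property (LP), namely the full $C^*$-algebra of the free group on $\aleph_1$ generators. A unital $C^*$-algebra has the LP if and only if it is a ucp retract of $C^*(F_{\aleph_1})$, and if it is nonseparable, then $C^*(F_{\aleph_1})$ is in turn a ucp retract of it. In particular, no $C^*$-algebra of density greater than $\aleph_1$ has the LP. We also characterize the LP by filtrations, and show that in a discrete group with the LP every countable subgroup lies in a countable almost malnormal subgroup.
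\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra $A$ has the \textit{lifting property} (LP) if each completely positive contractive (cpc) map from $A$ into a quotient $B/J$ lifts to a cpc map into $B$. The two basic sources of examples are the theorem of Choi and Effros \cite{CE76}, which covers separable nuclear algebras, and that of Kirchberg \cite[Lemma 3.3]{KIR94}, which covers the full $C^*$-algebras of countable free groups. Both proofs use separability in an essential way.

Little has been known without it. The algebra $\ell^\infty/c_0$ fails the LP, and Ozawa \cite[\S 3]{OZA} expected the same of $C^*(F_\kappa)$ for uncountable $\kappa$. Fournier-Facio and Willett \cite[Question 1.13]{FFW} asked whether any uncountable group has the LP. Gould \cite{GOU} recently used forcing and masas in the Calkin algebra to rule out all groups with an uncountable abelian subgroup. Behind these questions is a general one: which nonseparable $C^*$-algebras have the LP? We show that there is essentially one.

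Following \cite{GOU}, a unital $C^*$-algebra $A$ is a \textit{ucp retract} of $B$ if $\id_A$ factors through $B$ by unital completely positive (ucp) maps.

\begin{introthm}\label{uniq}[Theorem \ref{uniq2}]
The algebra $C^*(F_{\aleph_1})$ has the LP, and every nonseparable $C^*$-algebra $A$ with the LP is completely isomorphic to it. If $A$ is unital, then each of $A$ and $C^*(F_{\aleph_1})$ is a ucp retract of the other, and $A$ contains $C^*(F_{\aleph_1})$ as a unital $C^*$-subalgebra.
\end{introthm}

Since $C^*(F_{\aleph_1})$ is not exact, and exactness passes to unitizations and subalgebras, every exact $C^*$-algebra with the LP is separable. Thus the separability hypothesis of the Choi-Effros theorem is necessary for each individual nuclear algebra, and both theorems of \cite{GOU} follow.

One half of theorem \ref{uniq} comes from the following characterization. An \textit{open filtration} is a continuous $\omega_1$-chain of separable subalgebras with the LP, in which restriction of ucp maps from each algebra to the previous one is uniformly open; see definition \ref{open}.

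\begin{introthm}\label{char}[Theorem \ref{char2}]
For a unital $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
    \item $A$ has the LP,
    \item $A$ is a ucp retract of $C^*(F_{\aleph_1})$,
    \item $A$ has an open filtration.
\end{enumerate}
In particular, every $C^*$-algebra with the LP has density at most $\aleph_1$.
\end{introthm}

So Ozawa's expectation is right for $\kappa\geq\aleph_2$ and wrong for $\kappa=\aleph_1$. The class described by theorem \ref{uniq} is large. For example, it contains the unital full free product of any $\aleph_1$ separable unital $C^*$-algebras with the LP, each different from $\mathbb{C}$. Indeed, Boca's theorem \cite{BOC} combines ucp sections of quotient maps from $C^*(F_{\aleph_0})$ onto the factors into a ucp section of a quotient map from $C^*(F_{\aleph_1})$ onto the free product.

For groups we obtain a purely algebraic obstruction. A subgroup $H\leq G$ is \textit{almost malnormal} if $H\cap g^{-1}Hg$ is finite for all $g\in G\setminus H$.

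\begin{introthm}\label{grp}[Theorem \ref{grp2}]
Let $G$ be a discrete group such that $C^*(G)$ has the LP. Then $|G|\leq\aleph_1$, and every countable subgroup of $G$ is contained in a countable almost malnormal subgroup.
\end{introthm}

Hence every countably infinite subgroup of such a group has countable normalizer. For instance, $C^*(F_{\aleph_1}\times\mathbb{Z})$ fails the LP, although every abelian subgroup of $F_{\aleph_1}\times\mathbb{Z}$ is countable. All of these results are theorems of ZFC, and the proofs use no forcing.

\subsection{Related work}

The closest result to theorem \ref{uniq} is due to Roydor \cite[Theorem A.mb]{ROY}: if $A$ is separable, unital, non-nuclear and has the LP, then the identity of $C^*(F_{\aleph_0})$ is a point-norm limit of ucp maps factoring through $A$. This gives a local equivalence between the two algebras, in line with an observation of Ozawa \cite[\S 8]{OZA} about the examples known in 2004. Our factorization is exact, which is what a global classification requires, and its proof is independent of \cite{ROY}. We do not know whether Roydor's factorization can be made exact. Nor do we settle whether the LP and the local lifting property coincide for countable groups; for separable $C^*$-algebras they do not \cite{DT,ROY}.

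Our guide is the theory of nonmetrizable absolute retracts. Ditor and Haydon \cite{DH} proved that the space of probability measures on a compact space $K$ is an absolute retract precisely when $K$ is a Dugundji space of weight at most $\aleph_1$, and Haydon \cite{HAY} described Dugundji spaces by inverse systems of open maps. Theorem \ref{char} is a noncommutative counterpart of these results. The use of the $\Delta$-system lemma to find free coordinates goes back to work on Cantor cubes in dyadic spaces; see \cite{HAG}. On the operator algebraic side, we use Arveson's patching of lifts \cite{ARV}, excision of pure states \cite{AAP}, and an iteration modelled on the proof of Kadison's transitivity theorem. The last step is Pe{\l}czy\'nski's decomposition method, which has been applied to operator algebras by Arias \cite{ARI} and by Kirchberg \cite{KIR95}, among others.

\section{Proof of Theorem \ref{char}}

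Throughout, $\CC:=C^*(F_{\aleph_1})$, and $A^+$ is the unitization of $A$, with a new unit adjoined even if $A$ is unital. A unital $C^*$-algebra has the \textit{unital LP} if ucp maps from it into quotients of unital $C^*$-algebras have ucp lifts. The LP implies the unital LP: if $\psi$ is a cpc lift of a ucp map and $\omega$ is a state, then $\psi+\omega(\cdot)(1-\psi(1))$ is a ucp lift. Since cpc maps extend to ucp maps on unitizations \cite[2.2.1]{BROZ}, any $C^*$-algebra $A$ has the LP if and only if $A^+$ has the unital LP. Both properties pass to ucp retracts.

Inner products are linear in the second variable. For vectors in a Hilbert module $\mathcal{E}$, we write $\xi\eta^*\in\mathscr{L}(\mathcal{E})$ for the operator $\zeta\mapsto\xi\langle\eta,\zeta\rangle$. Every ucp map $\theta:A\rightarrow B$ has a \textit{dilation} $(\mathcal{E},\rho,\xi)$: a Hilbert $B$-module $\mathcal{E}$, a unital *-homomorphism $\rho:A\rightarrow\mathscr{L}(\mathcal{E})$, and a vector $\xi$ with $\theta(a)=\langle\xi,\rho(a)\xi\rangle$ \cite[Chapter 5]{LAN}. Finally, $\chi:\mathbb{R}\rightarrow[-1,1]$ is the nearest point map.

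Fix a unital $C^*$-algebra $A$ with the unital LP. Let $I$ be the set of its self-adjoint contractions, and let $D$ be the universal unital $C^*$-algebra generated by self-adjoint contractions $x_a$, $a\in I$. A \textit{parameter} in a unital $C^*$-algebra $B$ is an arbitrary function $y$ from $I$ to the self-adjoint contractions of $B$. It determines a unital *-homomorphism $\ev_y:D\rightarrow B$ by $x_a\mapsto y(a)$. Our main tool is a map which turns every parameter into a ucp map, and leaves ucp maps unchanged.

\begin{lem}\label{ret}
There is a ucp map $\sigma:A\rightarrow D$ such that the ucp maps $\Phi_y:=\ev_y\circ\sigma$ satisfy $\Phi_{\theta|_I}=\theta$ for every ucp map $\theta:A\rightarrow B$.
\end{lem}

\begin{proof}
Let $j:A\rightarrow U$ be the universal ucp map on $A$ \cite{KW}. That is, $j(A)$ generates $U$, and each ucp map $\theta:A\rightarrow B$ equals $\hat\theta j$ for a unital *-homomorphism $\hat\theta:U\rightarrow B$. Then $q:=\ev_{j|_I}:D\rightarrow U$ is onto. Let $\sigma$ be a ucp lift of $j$ through $q$. As $\ev_{\theta|_I}=\hat\theta q$, we get $\ev_{\theta|_I}\sigma=\hat\theta j=\theta$.
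\end{proof}

Fix such a $\sigma$. For $M\subseteq I$, let $A_M$ be the closed linear span of $M$, and let $D_M:=C^*(1,x_a:a\in M)$. Call $M$ \textit{closed} if it is countable, $A_M$ is a $C^*$-subalgebra containing $1$, and $\sigma(A_M)\subseteq D_M$. Each element of $D$ is a limit of polynomials in countably many of the $x_a$. So, by closing off in $\omega$ steps, every countable subset of $I$ is contained in a closed set. The union of a countable chain of closed sets is closed.

\begin{lem}\label{par}
The maps $\Phi_y$ have the following properties.
\begin{enumerate}
    \item For $F\subseteq A$ finite and $\eps>0$, there are a finite $Y\subseteq I$ and $\delta>0$ such that any two parameters $y,y'$, in any $B$, which are within $\delta$ on $Y$ satisfy $\|\Phi_y(c)-\Phi_{y'}(c)\|<\eps$ for $c\in F$.
    \item If $M$ is closed, there is a conditional expectation $E_M:A\rightarrow A_M$. If $\theta:A_M\rightarrow B$ is ucp and $y=\theta$ on $M$, then $\Phi_y=\theta$ on $A_M$.
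    \item Let $(N_\alpha)$ be an increasing, well-ordered family of closed sets and $\theta_\alpha:A\rightarrow B$ ucp maps with $\theta_\beta=\theta_\alpha$ on $A_{N_\alpha}$ for $\alpha<\beta$. Then there is a ucp map $A\rightarrow B$ which agrees with $\theta_\alpha$ on $A_{N_\alpha}$ for every $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), approximate each $\sigma(c)$ by a polynomial. For (2), note that the restriction of $\Phi_y$ to $A_M$ depends only on $y|_M$. Let $E_M:=\Phi_y$, where $y(a)=a$ on $M$ and $y=0$ elsewhere. This map takes values in $A_M$, and it agrees on $A_M$ with $\Phi_{\id|_I}=\id$. The second claim follows by applying lemma \ref{ret} to $\theta E_M$. For (3), take $\Phi_y$, where $y=\theta_\alpha$ on $N_\alpha$ and $y=0$ off $\bigcup_\alpha N_\alpha$.
\end{proof}

We now bound the density of $A$. The idea is that three random signs can have pairwise distributions which are compatible, yet come from no joint distribution. On an algebra that is too large, $\sigma$ would manufacture one.

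\begin{lem}\label{dens}
The density of $A$ is at most $\aleph_1$.
\end{lem}

\begin{proof}
Suppose not, and set $\eps:=1/100$. We choose finite sets $T_\alpha\subseteq I$, for $\alpha<\omega_2$, by recursion. At stage $\alpha$, the closed span of $1$ and $\bigcup_{\beta<\alpha}T_\beta$ is a proper self-adjoint subspace of $A$, so some hermitian functional of norm $2$ vanishes on it. Its Jordan decomposition is a difference of states $\omega_\alpha^+-\omega_\alpha^-$. Choose $b_\alpha\in I$ with $\pm\omega_\alpha^\pm(b_\alpha)>1-\eps$. Then choose $T_\alpha$ and a polynomial $p_\alpha$ in the $x_a$, $a\in T_\alpha$, with $\|\sigma(b_\alpha)-p_\alpha\|<\eps$.

By the $\Delta$-system lemma, after passing to a subfamily of size $\aleph_2$, the $T_\alpha$ have a common pairwise intersection $R$. After discarding the first member, $\omega_\alpha^+=\omega_\alpha^-$ on $R$ for all $\alpha$. By lemma \ref{ret}, the value of $p_\alpha$ at the parameter $\omega_\alpha^\pm|_I$ is at distance less than $2\eps$ from $\pm1$. This remains true if the common values on $R$ are replaced by a nearby rational point $r_\alpha\in[-1,1]^R$. Passing to a further subfamily and reindexing by $\omega_2$, we may assume that $r_\alpha=r$ for all $\alpha$.

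For $z\in\{\pm1\}^{\omega_2}$, let $y_z$ be the scalar parameter which equals $r$ on $R$, equals $\omega_\alpha^{z_\alpha}$ on $T_\alpha\setminus R$, and is $0$ elsewhere. The state $\omega_z:=\Phi_{y_z}$ depends weak* continuously on $z$ by lemma \ref{par}(1), and $|\omega_z(b_\alpha)-z_\alpha|<3\eps$. Hence $\omega_z((b_\alpha-z_\alpha)^2)<6\eps$, and
\begin{equation}\label{corr}
    \omega_z(b_\alpha^2)>1-6\eps,\qquad \omega_z\big((b_\alpha-z_\alpha z_\beta b_\beta)^2\big)<24\eps.
\end{equation}

For $\alpha\neq\beta$, let $Y_{\alpha\beta}$ and $\delta_{\alpha\beta}$ be given by lemma \ref{par}(1) for $\eps$ and the elements $b_\alpha^2$, $b_\beta^2$, $(b_\alpha\pm b_\beta)^2$. By uniform continuity, there is a finite set $f(\{\alpha,\beta\})\subseteq\omega_2$ such that changing a coordinate of $z$ outside this set moves $\omega_z(a)$ by less than $\delta_{\alpha\beta}/2$, for all $z$ and all $a\in Y_{\alpha\beta}$. Kuratowski's free set theorem \cite{KUR} says that for any map $f$ from pairs in $\omega_2$ to finite subsets of $\omega_2$, there are three distinct ordinals, none of which lies in the value of $f$ at the other two. Relabel them as $1,2,3$.

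Let $z$ range over the eight points which equal $1$ off these three coordinates, and put
\[\nu(z):=\tfrac18(1+z_1z_2+z_2z_3-z_1z_3),\qquad \ell:=\sum_z\nu(z)\,\omega_z.\]
Each $\nu(z)$ is $\pm1/4$, so $\sum_z|\nu(z)|=2$. For a pair $\{i,j\}\subseteq\{1,2,3\}$, define $\omega_{ij}$ by the same sum as $\ell$, but with the remaining coordinate of $z$ reset to $1$ in $\omega_z$. Then $\ell$ and $\omega_{ij}$ are within $\delta_{ij}$ on $Y_{ij}$. Summing $\nu$ over the remaining coordinate shows that $\omega_{ij}$ is the average of two states $\omega_z$. They have $z_iz_j=1$ for the pairs $\{1,2\}$ and $\{2,3\}$, and $z_iz_j=-1$ for the pair $\{1,3\}$.

Now let $y:=\chi\circ\ell|_I$ and $\omega:=\Phi_y$. The parameter $y$ is still within $\delta_{ij}$ of $\omega_{ij}$ on $Y_{ij}$. By lemma \ref{ret} and \eqref{corr}, we have $\omega(b_1^2)>1-7\eps$, while the state $\omega$ is less than $25\eps=1/4$ on each of
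\[(b_1-b_2)^2,\qquad (b_2-b_3)^2,\qquad (b_1+b_3)^2.\]
As $2b_1=(b_1-b_2)+(b_2-b_3)+(b_1+b_3)$, the triangle inequality for the seminorm $\omega(a^*a)^{1/2}$ gives $\omega(b_1^2)<9/16$, a contradiction.
\end{proof}

We turn to sufficient conditions for the LP, and drop the standing assumption on $A$.

\begin{defn}\label{open}
A unital inclusion $C\subseteq C'$ of $C^*$-algebras is \textit{open} if there is a conditional expectation $C'\rightarrow C$, and for every finite $F\subseteq C'$ and $\eps>0$ there are a finite $F_0\subseteq C$ and $\delta>0$ with the following property. Whenever $\Theta:C'\rightarrow B$ and $\theta:C\rightarrow B$ are ucp maps which are within $\delta$ on $F_0$, the map $\theta$ has a ucp extension $\Theta^\sharp:C'\rightarrow B$ which is within $\eps$ of $\Theta$ on $F$.

An \textit{open filtration} of a unital $C^*$-algebra $A$ is an increasing family $(C_\alpha)_{\alpha<\omega_1}$ of separable unital subalgebras with the LP, with union $A$, such that each inclusion $C_\alpha\subseteq C_{\alpha+1}$ is open and $C_\gamma=\overline{\bigcup_{\alpha<\gamma}C_\alpha}$ for limit $\gamma$.
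\end{defn}

\begin{lem}\label{filt}
A unital $C^*$-algebra with an open filtration has the unital LP.
\end{lem}

\begin{proof}
Let $\phi:A\rightarrow B/J$ be ucp. We construct ucp lifts of the maps $\phi|_{C_\alpha}$, each extending the earlier ones. The first exists by the LP of $C_0$, and at limit stages we extend by continuity. So let $C:=C_\alpha$ and $C':=C_{\alpha+1}$, and let $\theta$ be a ucp lift of $\phi|_C$.

Suppose that $\Theta:C'\rightarrow B$ is a ucp lift of $\phi|_{C'}$ and that $\Theta^\sharp:C'\rightarrow B$ is a ucp extension of $\theta$. Let $e$ run through an approximate unit of $J$ which is quasicentral in $B$, and put
\[\Theta_e:=e^{1/2}\Theta^\sharp(\cdot)e^{1/2}+(1-e)^{1/2}\Theta(\cdot)(1-e)^{1/2}.\]
Each $\Theta_e$ is a ucp lift of $\phi|_{C'}$, and $\Theta_e(c)-\Theta(c)-e(\Theta^\sharp(c)-\Theta(c))\rightarrow0$ for $c\in C'$. Since $\theta(c)-\Theta(c)\in J$ for $c\in C$, it follows that
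\begin{equation}\label{patch}
\begin{gathered}
    \Theta_e(c)\rightarrow\theta(c)\quad(c\in C),\\
    \limsup_e\|\Theta_e(c)-\Theta(c)\|\leq\|\Theta^\sharp(c)-\Theta(c)\|\quad(c\in C').
\end{gathered}
\end{equation}

Choose increasing finite sets $F_n$ with dense union in $C'$. Let $G_n\subseteq C$ and $\delta_n$ witness openness for $F_n$ and $2^{-n}$. We may assume that the $G_n$ increase with dense union in $C$, and that $\delta_n\rightarrow0$. Apply \eqref{patch} to any ucp lift of $\phi|_{C'}$ and to the composition of $\theta$ with the conditional expectation. This gives a ucp lift $\Theta_1$ within $\delta_1$ of $\theta$ on $G_1$. Given a ucp lift $\Theta_n$ within $\delta_n$ of $\theta$ on $G_n$, openness provides an extension $\Theta^\sharp$ of $\theta$ within $2^{-n}$ of $\Theta_n$ on $F_n$. Then \eqref{patch} gives a ucp lift $\Theta_{n+1}$ which is within $\delta_{n+1}$ of $\theta$ on $G_{n+1}$ and within $2^{-n+1}$ of $\Theta_n$ on $F_n$. The $\Theta_n$ converge pointwise to a ucp lift of $\phi|_{C'}$ which extends $\theta$.
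\end{proof}

\begin{lem}\label{free}
For nonempty sets $X\subseteq X'$, the inclusion $C^*(F_X)\subseteq C^*(F_{X'})$ is open.
\end{lem}

\begin{proof}
Sending the generators in $X'\setminus X$ to $1$ defines a conditional expectation $E$. It suffices to treat a finite set $F$ of group elements. Let these have length at most $L$, and let $X_0\subseteq X$ be a nonempty finite set containing the generators from $X$ which occur in them. Put $t:=1/(4|X_0|)$, so that the sum of $t^{|g|}$ over the words $g\in F_{X_0}$ of length $k$ is at most $2^{-k}$. Fix integers $N,n\geq1$ and $\delta>0$, and suppose that $\Theta$ and $\theta$ are within $\delta$ on the words of length at most $n$ in $F_{X_0}$.

Let $(\mathcal{E}_1,\rho_1,\xi_1)$ and $(\mathcal{E}_2,\rho_2,\xi_2)$ be dilations of $\Theta$ and $\theta E$, and let $\rho:=\rho_1\oplus\rho_2$. We find a unitary which almost commutes with $\rho(X_0)$ and carries $\xi_1$ close to $\xi_2$. Put $\zeta:=(\xi_1-\xi_2)/\sqrt2$, $\zeta':=(\xi_1+\xi_2)/\sqrt2$, and
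\[S:=\sum_{g\in F_{X_0}}t^{|g|}\,(\rho(g)\zeta)(\rho(g)\zeta)^*\in\mathscr{L}(\mathcal{E}_1\oplus\mathcal{E}_2).\]
Then $S$ dominates the projection $\zeta\zeta^*$, and $tS\leq\rho(x)S\rho(x)^*\leq t^{-1}S$ for $x\in X_0$. Since $\langle\zeta',\rho(g)\zeta\rangle=(\Theta(g)-\theta(g))/2$, we also have $\|\langle\zeta',S\zeta'\rangle\|\leq\delta^2+2^{-n}$.

The functions $f_k(s):=s/(s+t^k)$ are operator monotone on $[0,\infty)$, and $f_k(t^{\pm1}s)=f_{k\mp1}(s)$. Therefore
\[f_{k-1}(S)\leq\rho(x)f_k(S)\rho(x)^*\leq f_{k+1}(S)\qquad(x\in X_0).\]
Let $e:=\frac1N\sum_{k=N+1}^{2N}f_k(S)$, a positive contraction. Telescoping gives $\|[e,\rho(x)]\|\leq1/N$ for $x\in X_0$. From $(1+t^N)^{-1}\zeta\zeta^*\leq e\leq t^{-2N}S$ we get
\[\|(1-e)\zeta\|^2\leq t^N,\qquad\|e\zeta'\|^2\leq t^{-2N}(\delta^2+2^{-n}).\]
So $u:=\exp(i\pi e)$ satisfies $\|[u,\rho(x)]\|\leq\pi/N$ for $x\in X_0$, and
\[\|u\xi_1-\xi_2\|\leq\|u\zeta+\zeta\|+\|u\zeta'-\zeta'\|\leq\gamma:=\pi t^{N/2}+\pi t^{-N}(\delta^2+2^{-n})^{1/2}.\]

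Define a representation $\rho^\sharp$ of $F_{X'}$ by $\rho^\sharp(x):=\rho(x)$ for $x\in X$ and $\rho^\sharp(x):=u\rho(x)u^*$ for $x\in X'\setminus X$. Then $\Theta^\sharp:=\langle\xi_2,\rho^\sharp(\cdot)\xi_2\rangle$ extends $\theta$. For $w\in F$ we have $\|\rho^\sharp(w)-u\rho(w)u^*\|\leq L\pi/N$, and so $\|\Theta^\sharp(w)-\Theta(w)\|\leq L\pi/N+2\gamma$. This is as small as we like if we first take $N$ large, and then take $n$ large and $\delta$ small.
\end{proof}

\begin{lem}\label{c0}
The algebra $c_0(\CC)^+$ is a ucp retract of $\CC$, and $\CC$ has the LP.
\end{lem}

\begin{proof}
View $c_0(\CC)^+$ as the algebra of sequences in $\CC$ which converge to a scalar. Partition the free generators into a singleton $\{u\}$ and sets $X_1,X_2,\dots$ of size $\aleph_1$, and let $j_n:\CC\rightarrow C^*(F_{X_n})\subseteq\CC$ be an isomorphism given by a bijection of generators. Define a unital *-homomorphism $P:\CC\rightarrow c_0(\CC)^+$ by sending $u$ to $(e^{i/n})_n$, and sending $j_n(v)$, for a generator $v$, to the sequence with $v$ in place $n$ and $1$ elsewhere. Choose disjointly supported continuous functions $f_n:\mathbb{T}\rightarrow[0,1]$ with $f_n(e^{i/n})=1$. Then
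\[T((c_n)_n):=\sum_nf_n(u)j_n(c_n)f_n(u)\]
converges in norm and defines a cpc map $c_0(\CC)\rightarrow\CC$ with $PT=\id$. Its unital extension proves the first claim.

By lemma \ref{free} and \cite[Lemma 3.3]{KIR94}, the algebras $C^*(F_{\omega+\alpha})$, $\alpha<\omega_1$, form an open filtration of $\CC$. So $\CC$ has the unital LP by lemma \ref{filt}, and hence so does $c_0(\CC)^+$. Thus $c_0(\CC)$ has the LP, and so does its direct summand $\CC$.
\end{proof}

\begin{thm}\label{char2}
For a unital $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
    \item $A$ has the LP,
    \item $A$ is a ucp retract of $C^*(F_{\aleph_1})$,
    \item $A$ has an open filtration.
\end{enumerate}
In particular, every $C^*$-algebra with the LP has density at most $\aleph_1$.
\end{thm}

\begin{proof}
Suppose that $A$ has the unital LP. By lemma \ref{dens}, $A$ is generated by at most $\aleph_1$ unitaries, so it is a quotient of $\CC$. Lifting $\id_A$ gives (2). Thus (1) implies (2), and by lemma \ref{filt}, (3) implies (2). By lemma \ref{c0}, (2) implies (1). In particular, the unital LP and the LP coincide for unital algebras.

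Assume (1). By lemma \ref{dens}, there is an increasing family $(N_\alpha)_{\alpha<\omega_1}$ of closed sets, with unions at limit stages, such that $\bigcup_\alpha A_{N_\alpha}=A$. Each $A_{N_\alpha}$ has the LP, being a ucp retract of $A$ by lemma \ref{par}(2). It remains to see that $A_M\subseteq A_N$ is open for closed sets $M\subseteq N$. Given a finite $F\subseteq A_N$ and $\eps>0$, take $Y$ and $\delta$ from lemma \ref{par}(1), and put $F_0:=Y\cap M$. If $\Theta:A_N\rightarrow B$ and $\theta:A_M\rightarrow B$ are within $\delta$ on $F_0$, let $y:=\theta$ on $M$ and $y:=\Theta E_N$ on $I\setminus M$. Then $\Phi_y$ extends $\theta$ and is within $\eps$ of $\Theta$ on $F$. This proves (3).

For the last assertion, apply lemma \ref{dens} to the unitization.
\end{proof}

\section{Proof of Theorem \ref{uniq}}

Until theorem \ref{uniq2}, $A$ is a nonseparable unital $C^*$-algebra with the LP, and we keep the notation of lemmas \ref{ret} and \ref{par}. Our goal is a ucp map on $A$ which sends $\aleph_1$ self-adjoint contractions to prescribed symmetries. A $\Delta$-system argument by itself does this only up to an error. To remove the error, we show that elements of $A$ can also be made to imitate rank one projections in a dilation, and we use them to make corrections of small norm.

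The first lemma says that, over a suitable separable subalgebra, the behaviour of any element can be reproduced by a twin which is independent of all earlier choices.

\begin{lem}\label{twin}
There are a closed set $M_0$ and a pure state $\omega_0$ of $A_0:=A_{M_0}$ with the following properties.
\begin{enumerate}
    \item The state $\omega_0$ has two distinct state extensions to $A$.
    \item Let $M\supseteq M_0$ be closed, let $\theta,\psi:A\rightarrow B$ be ucp maps which agree on $A_0$, let $c\in A$ be a positive contraction, and let $\eps>0$. Then there are a positive contraction $c'\in A$ and a ucp map $\theta':A\rightarrow B$ such that $\theta'=\theta$ on $A_M$ and $\|\theta'(c')-\psi(c)\|<\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
A \textit{pattern} is a triple $(p,R,\delta)$, where $R$ is a finite tuple from $I$, $p$ is a noncommutative polynomial over $\mathbb{Q}[i]$ in $|R|+n$ variables for some $n\geq0$, and $\delta$ is a positive rational. A \textit{realization} of it is a pair $(c,S)$, where $c\in A$ is a positive contraction and $S$ is an $n$-tuple of distinct elements of $I$ outside $R$, such that
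\[\|\sigma(c)-p(x_R,x_S)\|<\delta.\]
Call a pattern \textit{bounded} if some countable set $Z\subseteq I$ meets $S$ for every realization $(c,S)$.

We will use the following observation. Let $(c,S)$ and $(c',S')$ realize $(p,R,\delta)$, let $M\supseteq R$ be a closed set disjoint from $S'$, and let $\theta,\psi:A\rightarrow B$ be ucp maps which agree on $R$. Define a parameter by $y(S'_k):=\psi(S_k)$ for $k\leq n$, and $y:=\theta$ off $S'$. Then $\ev_y(p(x_R,x_{S'}))=\ev_{\psi|_I}(p(x_R,x_S))$. By lemmas \ref{ret} and \ref{par}(2),
\begin{equation}\label{copy}
    \Phi_y=\theta\text{ on }A_M,\qquad\|\Phi_y(c')-\psi(c)\|<2\delta.
\end{equation}

As $A$ is nonseparable, there are a rational $\delta_0>0$ and uncountably many positive contractions at mutual distances greater than $4\delta_0$. Approximate their images under $\sigma$ by polynomials, and apply the $\Delta$-system lemma and the pigeonhole principle. We obtain one pattern $(p_0,R_0,\delta_0)$ with realizations $(c_\alpha,S_\alpha)$, $\alpha<\omega_1$, such that the $S_\alpha$ are pairwise disjoint and $\|c_0-c_1\|>4\delta_0$.

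Only countably many patterns have $R$ inside a given countable set. So, by closing off, there is a closed set $M_0$ which contains $R_0$, $c_0$, $c_1$, and a set $Z$ witnessing boundedness for each bounded pattern with $R\subseteq M_0$.

Let $\omega_0$ be a pure state of $A_0$ with $|\omega_0(c_0-c_1)|>4\delta_0$, and extend it to a state $\omega$ of $A$. Choose $\alpha$ such that $S_\alpha$ is disjoint from $M_0$. For $k=0,1$, apply \eqref{copy} to $(c_k,S_k)$ and $(c_\alpha,S_\alpha)$, with $M=M_0$ and $\theta=\psi=\omega$. This gives an extension of $\omega_0$ whose value at $c_\alpha$ is within $2\delta_0$ of $\omega_0(c_k)$. The two extensions are distinct, which proves (1).

For (2), choose a rational $0<\delta<\eps/2$ and approximate $\sigma(c)$ within $\delta$ by a polynomial over $\mathbb{Q}[i]$. Splitting its variables according to membership in $M_0$, we see that $(c,S)$ realizes a pattern $(p,R,\delta)$ with $R\subseteq M_0$ and $S$ disjoint from $M_0$. By the choice of $M_0$, this pattern is not bounded. So it has a realization $(c',S')$ with $S'$ disjoint from $M$, and \eqref{copy} applies.
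\end{proof}

Fix $M_0$, $A_0$ and $\omega_0$ as in lemma \ref{twin}. Call a ucp map $\theta:A\rightarrow B$ \textit{based} if $\theta(a)=\omega_0(a)1$ for all $a\in A_0$.

\begin{lem}\label{rank}
Let $(\mathcal{E},\rho,\xi)$ be a dilation of a based ucp map $A\rightarrow B$, let $r\in B$ be a projection, and let $\eps>0$. Then there are a positive contraction $c\in A$ and a ucp map $\psi:A\rightarrow\mathscr{L}(\mathcal{E})$ such that $\psi=\rho$ on $A_0$ and $\|\psi(c)-(\xi r)\xi^*\|<\eps$.
\end{lem}

\begin{proof}
Let $(\pi_0,H,\Omega)$ be the GNS triple of $\omega_0$. We first solve the problem in the unital $C^*$-algebra
\[\tilde A:=\{(a,\pi_0(a)+k):a\in A_0,\ k\in\mathscr{K}(H)\}\subseteq A_0\oplus\mathscr{B}(H).\]
Write $\tilde a:=(a,\pi_0(a))$ for $a\in A_0$, and $q:=(0,\Omega\Omega^*)$. We claim that there are a positive contraction $c\in A$ and a ucp map $\Gamma:A\rightarrow\tilde A$ with $\Gamma(a)=\tilde a$ for $a\in A_0$ and $\|\Gamma(c)-q\|<\eps$.

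Let $p\in A_0^{**}\subseteq A^{**}$ be the support projection of $\omega_0$. By purity, $pap=\omega_0(a)p$ for $a\in A_0$, so a state of $A$ extends $\omega_0$ exactly when it takes the value $1$ at $p$. By lemma \ref{twin}(1), there are two distinct such states. Take the Jordan decomposition of their difference in the predual of $pA^{**}p$ and normalize its two parts. This gives extensions $\omega^\pm$ of $\omega_0$ with $\|\omega^+-\omega^-\|=2$. So there is a positive contraction $d\in A$ with $\omega^-(d)<\eps$ and $\omega^+(d)>1-\eps$. Compressing the GNS representation of $\omega^\pm$ to the cyclic subspace of $A_0$ gives ucp extensions $\Psi^\pm:A\rightarrow\mathscr{B}(H)$ of $\pi_0$ with $\langle\Omega,\Psi^\pm(\cdot)\Omega\rangle=\omega^\pm$. Put $\Psi:=\Psi^-\oplus\Psi^+$.

Consider the representation $\Pi(a,T):=\pi_0(a)\oplus T$ of $\tilde A$. Its range contains $0\oplus\mathscr{K}(H)$, and $\pi_0$ is irreducible, so the range is strongly dense in $\mathscr{B}(H)\oplus\mathscr{B}(H)$. Also $\Pi(\tilde a)=\Psi(a)$ for $a\in A_0$. By Kaplansky's density theorem, there is a net of parameters $y$ in $\tilde A$ such that $y(a)=\tilde a$ for $a\in M_0$, and $\Pi(y(a))\rightarrow\Psi(a)$ strongly for all $a\in I$. Since $\sigma(d)$ is a norm limit of polynomials,
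\[\Pi(\Phi_y(d))=\Phi_{\Pi\circ y}(d)\rightarrow\Phi_{\Psi|_I}(d)=\Psi(d)\]
strongly. Let $\Gamma:=\Phi_y$ for $y$ far enough along the net. Then $\Gamma(a)=\tilde a$ on $A_0$ by lemma \ref{par}(2). Moreover, writing $\Gamma(d)=(a_0,\pi_0(a_0)+k)$, we have
\[0\leq t^-:=\omega_0(a_0)<\eps,\qquad 1-\eps<t^+:=\omega_0(a_0)+\langle\Omega,k\Omega\rangle\leq1.\]

By \cite{AAP} (see also \cite[1.4.10]{BROZ}), there is a net of positive contractions $e\in A_0$ with $\omega_0(e)=1$ and $\|eae-\omega_0(a)e^2\|\rightarrow0$ for all $a\in A_0$. Then $\pi_0(e)\Omega=\Omega$, and $\pi_0(e)\pi_0(a)\Omega=\pi_0(eae)\Omega\rightarrow0$ whenever $\omega_0(a)=0$. So $\pi_0(e)\rightarrow\Omega\Omega^*$ strongly, and therefore $\pi_0(e)k\pi_0(e)\rightarrow\langle\Omega,k\Omega\rangle\Omega\Omega^*$ in norm. As $A_0$ lies in the multiplicative domain of $\Gamma$, we have $\Gamma(ede)=\tilde e\,\Gamma(d)\,\tilde e$, and hence
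\[\big\|\Gamma(ede)-t^-(\tilde e^2-q)-t^+q\big\|\rightarrow0.\]
Here $\tilde e^2-q$ is a positive contraction orthogonal to $q$. So $c:=ede$ proves the claim for $e$ far enough along the net.

It remains to transport $\Gamma$ to $\mathscr{L}(\mathcal{E})$. Since the given map is based, $\pi_0(a)\Omega\mapsto\rho(a)\xi r$ extends to a linear map $V:H\rightarrow\mathcal{E}$ such that
\[\langle Vh,Vh'\rangle=\langle h,h'\rangle r,\qquad(Vh)r=Vh,\qquad\rho(a)V=V\pi_0(a)\quad(a\in A_0).\]
Hence $hh'^*\mapsto(Vh)(Vh')^*$ extends to a *-homomorphism $\iota:\mathscr{K}(H)\rightarrow\mathscr{L}(\mathcal{E})$ with $\rho(a)\iota(k)=\iota(\pi_0(a)k)$. It follows that
\[\kappa(a,\pi_0(a)+k):=\rho(a)+\iota(k)\]
is a unital *-homomorphism on $\tilde A$, with $\kappa(\tilde a)=\rho(a)$ and $\kappa(q)=(\xi r)\xi^*$. Take $\psi:=\kappa\Gamma$.
\end{proof}

The next lemma is the correction step. The size of the correction depends only on the old error, while the new error is arbitrarily small.

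\begin{lem}\label{step}
Let $\theta:A\rightarrow B$ be a based ucp map, $s\in B$ a self-adjoint unitary, and $M\supseteq M_0$ a closed set. Let $b\in M$ satisfy $\|\theta(b)-s\|\leq\delta$. Then for every $\delta'>0$ there are $b'\in I$ and a ucp map $\theta':A\rightarrow B$ such that
\[\theta'=\theta\text{ on }A_M,\qquad\|b'-b\|\leq6\sqrt\delta,\qquad\|\theta'(b')-s\|\leq\delta'.\]
\end{lem}

\begin{proof}
Let $(\mathcal{E},\rho,\xi)$ be a dilation of $\theta$. Put $r:=(1+s)/2$, and consider the projections $Q:=\xi\xi^*$ and $P:=(\xi r)\xi^*$. The vector $\eta:=\xi s-\rho(b)\xi$ satisfies
\[\langle\eta,\eta\rangle\leq2-s\theta(b)-\theta(b)s\leq2\delta.\]
Expanding $\eta$, we find that
\[K:=\eta\xi^*+\xi\eta^*(1-Q)=2P-Q-\rho(b)Q-Q\rho(b)+Q\rho(b)Q.\]
So $K$ is a self-adjoint element of $C^*(\rho(b),P,Q)$, with $\|K\|\leq2\|\eta\|\leq3\sqrt\delta$ and $K\xi=\eta$. Thus $(\rho(b)+K)\xi=\xi s$. By polynomial approximation,
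\begin{equation}\label{eig}
    \chi(\rho(b)+K)\,\xi=\xi\,\chi(s)=\xi s.
\end{equation}

Fix $n\geq1$. By lemma \ref{rank} for the projection $1$, followed by lemma \ref{twin}(2), there are a positive contraction $c_n\in A$ and a ucp map $A\rightarrow\mathscr{L}(\mathcal{E})$ which agrees with $\rho$ on $A_M$ and sends $c_n$ within $1/n$ of $Q$. Choose a closed set containing $M\cup\{c_n\}$, and apply the same two lemmas again, to this new map and the projection $r$. We obtain a positive contraction $d_n\in A$ and a ucp map $\Psi_n:A\rightarrow\mathscr{L}(\mathcal{E})$ with
\[\Psi_n=\rho\text{ on }A_M,\qquad\|\Psi_n(c_n)-Q\|<1/n,\qquad\|\Psi_n(d_n)-P\|<1/n.\]

Together the $\Psi_n$ define a ucp map
\[\Psi:\ell^\infty(A)\rightarrow\ell^\infty(\mathscr{L}(\mathcal{E}))/c_0(\mathscr{L}(\mathcal{E})).\]
Identify elements of $A$ and of $\mathscr{L}(\mathcal{E})$ with constant sequences. Then $b$ lies in the multiplicative domain of $\Psi$. So do $(c_n)$ and $(d_n)$, since they are positive contractions which $\Psi$ sends to the projections $Q$ and $P$. Therefore $\Psi$ restricts to a *-homomorphism from $C^*(1,b,(c_n),(d_n))$ onto $C^*(1,\rho(b),Q,P)$. Lift $K$ through it to a self-adjoint element $(k_n)$ of norm at most $3\sqrt\delta$, and let $b_n':=\chi(b+k_n)\in I$. Then $\|b_n'-b\|\leq2\|k_n\|\leq6\sqrt\delta$, and $\Psi_n(b_n')\rightarrow\chi(\rho(b)+K)$ in norm. By \eqref{eig}, $b':=b_n'$ and $\theta':=\langle\xi,\Psi_n(\cdot)\xi\rangle$ work for large $n$.
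\end{proof}

\begin{lem}\label{exact}
Let $(s_\alpha)_{\alpha<\omega_1}$ be self-adjoint unitaries in a unital $C^*$-algebra $B$. There are a ucp map $\Phi:A\rightarrow B$ and elements $b_\alpha\in I$ with $\Phi(b_\alpha)=s_\alpha$ for all $\alpha$.
\end{lem}

\begin{proof}
We first treat a single self-adjoint unitary $s$. Let $\theta$ be based and $M\supseteq M_0$ closed. Start with $\theta^0:=\theta$, $b^0:=0$, and a closed set $M^0\supseteq M\cup\{0\}$, so that $\|\theta^0(b^0)-s\|\leq1$. Lemma \ref{step} recursively gives based ucp maps $\theta^n$, increasing closed sets $M^n$, and elements $b^n\in M^n$ such that
\[\theta^{n+1}=\theta^n\text{ on }A_{M^n},\qquad\|b^{n+1}-b^n\|\leq6\cdot2^{-n},\qquad\|\theta^n(b^n)-s\|\leq4^{-n}.\]
Let $b:=\lim_nb^n\in I$. By lemma \ref{par}(3), some ucp map $\theta'$ agrees with $\theta^n$ on $A_{M^n}$ for every $n$. Then $\theta'=\theta$ on $A_M$ and $\theta'(b)=s$.

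Now we construct increasing closed sets $N_\alpha\supseteq M_0$, based ucp maps $\theta_\alpha$, and elements $b_\alpha\in N_\alpha$, such that $\theta_\alpha(b_\alpha)=s_\alpha$ and $\theta_\alpha=\theta_\beta$ on $A_{N_\beta}$ for $\beta<\alpha$. For $\alpha=0$, apply the previous paragraph to $M_0$ and $\omega(\cdot)1$, where $\omega$ is a state extending $\omega_0$. For $0<\alpha<\omega_1$, apply it to the closed set $\bigcup_{\beta<\alpha}N_\beta$ and the map which lemma \ref{par}(3) produces from $(\theta_\beta)_{\beta<\alpha}$. In both cases, let $N_\alpha$ be a closed set containing the given one and the new element $b_\alpha$. A last application of lemma \ref{par}(3) gives $\Phi$.
\end{proof}

\begin{thm}\label{uniq2}
The algebra $C^*(F_{\aleph_1})$ has the LP, and every nonseparable $C^*$-algebra $A$ with the LP is completely isomorphic to it. If $A$ is unital, then each of $A$ and $C^*(F_{\aleph_1})$ is a ucp retract of the other, and $A$ contains $C^*(F_{\aleph_1})$ as a unital $C^*$-subalgebra.
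\end{thm}

\begin{proof}
By lemma \ref{c0}, $\CC$ has the LP. Suppose first that $A$ is unital. By theorem \ref{char2}, $A$ is a ucp retract of $\CC$.

For the reverse direction, let $W$ be the free product of $\aleph_1$ copies of $\mathbb{Z}_2$, with generators $s_\alpha$. Let $\Phi:A\rightarrow C^*(W)$ and $b_\alpha$ be given by lemma \ref{exact}. There is a unital *-homomorphism $C^*(W)\rightarrow M_2(A)$ with
\[s_\alpha\mapsto\begin{pmatrix}b_\alpha&(1-b_\alpha^2)^{1/2}\\(1-b_\alpha^2)^{1/2}&-b_\alpha\end{pmatrix}.\]
Its upper left corner is a ucp map $T:C^*(W)\rightarrow A$ with $T(s_\alpha)=b_\alpha$. The ucp map $\Phi T$ fixes the unitaries $s_\alpha$, so they lie in its multiplicative domain, and $\Phi T=\id$. The elements $s_0s_\alpha$, $0<\alpha<\omega_1$, freely generate a subgroup of $W$. So $\CC$ is a ucp retract of $C^*(W)$ \cite[\S 2.5]{BROZ}, and therefore of $A$.

Next, let $\phi_1:\CC\rightarrow A$ and $\phi_2:A\rightarrow\CC$ be ucp with $\phi_2\phi_1=\id$, and let $u_\alpha$ be the generators of $\CC$. The contractions $\phi_1(u_\alpha)$ are sent to unitaries by $\phi_2$, so the multiplicative domain $A'$ of $\phi_2$ is mapped onto $\CC$. Let $D'$ be the universal unital $C^*$-algebra on self-adjoint contractions $h_\alpha$, $\alpha<\omega_1$. It is a quotient of $\CC$, and thus of $A'$. Lifting the $h_\alpha$ to self-adjoint contractions in $A'$ gives a unital *-homomorphism $D'\rightarrow A'$ which splits the quotient map, so $D'$ embeds into $A$. In turn, $u_\alpha\mapsto\exp(i\pi h_\alpha)$ embeds $\CC$ into $D'$, because every unitary on a Hilbert space equals $\exp(i\pi h)$ for a self-adjoint contraction $h$.

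Write $\cong$ for complete isomorphism, and let $X:=c_0(\CC)$, so that $X\cong c_0(X)\cong X\oplus X$. If $E$ is a completely complemented subspace of $X$, say $X\cong E\oplus E'$, then
\begin{equation}\label{pel}
    X\cong c_0(E)\oplus c_0(E')\cong E\oplus c_0(E)\oplus c_0(E')\cong E\oplus X.
\end{equation}
Now $A$ is completely complemented in $\CC$, and hence in $X$. By lemma \ref{c0}, $X$ is completely complemented in $\CC$, and hence in $A$, say $A\cong X\oplus Y$. By \eqref{pel},
\[A\cong X\oplus X\oplus Y\cong X\oplus A\cong X.\]
This applies to $\CC$ as well, so $A\cong\CC$.

Finally, let $A$ be nonunital. Then $A^+$ has the unital LP, and hence the LP by the proof of theorem \ref{char2}. So $A^+\cong X\cong\mathbb{C}\oplus X$, using \eqref{pel}. Any two distinct closed hyperplanes $H_1,H_2$ of an operator space are completely isomorphic, as both are completely isomorphic to $(H_1\cap H_2)\oplus\mathbb{C}$. Hence $A\cong X\cong\CC$.
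\end{proof}

\section{Proof of Theorem \ref{grp}}

For groups, we test the maps $\Phi_y$ on the left regular representation $\lambda$, conjugated by slowly varying functions.

\begin{thm}\label{grp2}
Let $G$ be a discrete group such that $C^*(G)$ has the LP. Then $|G|\leq\aleph_1$, and every countable subgroup of $G$ is contained in a countable almost malnormal subgroup.
\end{thm}

\begin{proof}
Distinct group elements are at distance at least $\sqrt2$ in $A:=C^*(G)$, so $|G|\leq\aleph_1$ by lemma \ref{dens}. Starting from a given countable subgroup $H_0$, choose increasing closed sets $N_n$ and countable subgroups $H_n$ with
\[C^*(H_n)\subseteq A_{N_n}\subseteq C^*(H_{n+1}).\]
Their unions $M$ and $H$ satisfy $A_M=C^*(H)$. We show that $H$ is almost malnormal.

Suppose that $K:=H\cap g^{-1}Hg$ is infinite for some $g\notin H$. Let $\ell$ be a proper length function on $H$, and choose $h_n\in K\setminus\{1\}$ with $\ell(h_n)\rightarrow\infty$. Define $f_n:G\rightarrow\mathbb{R}$ by $f_n:=\pi\ell/\ell(h_n)$ on $H$ and $f_n:=0$ elsewhere. Let $w_n$ be multiplication by $e^{if_n}$ on $\ell^2(G)$. For $h\in H$ and $t\in G$ we have $|f_n(ht)-f_n(t)|\leq\pi\ell(h)/\ell(h_n)$. Hence $\|[w_n,\lambda(a)]\|\rightarrow0$ for all $a\in C^*(H)$.

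Let $y_n(a):=\lambda(a)$ for $a\in M$ and $y_n(a):=w_n\lambda(a)w_n^*$ for $a\in I\setminus M$, and put $\Psi_n:=\Phi_{y_n}$. By lemmas \ref{ret} and \ref{par},
\[\Psi_n=\lambda\text{ on }C^*(H),\qquad\|\Psi_n(g)-w_n\lambda(g)w_n^*\|\rightarrow0.\]
The algebra $C^*(H)$ lies in the multiplicative domain of $\Psi_n$. So for $h\in K$,
\[\Psi_n(g)\lambda(h)=\Psi_n(gh)=\lambda(ghg^{-1})\Psi_n(g).\]
Thus $\lambda(g)^*\Psi_n(g)$ commutes with $\lambda(K)$, and its diagonal matrix entries at $1$ and at $h_n$ are equal. However, $\lambda(g)^*w_n\lambda(g)w_n^*$ is multiplication by $t\mapsto e^{i(f_n(gt)-f_n(t))}$, which is $1$ at $t=1$ and $-1$ at $t=h_n$. For large $n$, this is a contradiction.
\end{proof}

\end{document}
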